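\documentclass[11pt]{article}
\usepackage{fullpage,amsfonts,amssymb,amsmath,amsthm}

\newtheorem{mythm}{Theorem}
\newtheorem{mylem}[mythm]{Lemma}
\newtheorem{myclm}[mythm]{Claim}
\newtheorem{mycor}[mythm]{Corollary}

\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Opt}{Opt}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\KL}{KL}
\newcommand{\eps}{\varepsilon}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Polytime}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\AM}{\mathsf{AM}}
\newcommand{\prAM}{\mathsf{prAM}}
\newcommand{\PH}{\mathsf{PH}}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\Sig}[1]{\mathsf{\Sigma}_{#1}\mathsf{P}}

\begin{document}

\title{A Polynomial-Hierarchy Bound for Stochastic CSPs\\ and Low-Error Interactive Proofs}
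\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that an interactive proof in which the prover sends $b$ bits and the soundness error is $2^{-\lambda}$ can be simulated in polynomial time with $O(1+b/\lambda)$ alternations, whatever its number of rounds. The same holds with knowledge complexity in place of $b$. Thus proof systems with error $2^{-\Omega(b)}$ stay inside the Polynomial Hierarchy, and protocols for $\PSPACE$ cannot be amplified at constant communication cost per bit of soundness unless the hierarchy collapses. Petrank and Tardos had obtained such a containment when $\lambda$ exceeds three times the knowledge complexity.

As a consequence, stochastic constraint-satisfaction games with polynomially many rounds, which are $\PSPACE$-hard to approximate in general, can be approximated to any constant accuracy within the hierarchy once each random variable occurs in boundedly many constraints. So this PCP characterization of $\PSPACE$, unlike those of $\NP$ and the Polynomial Hierarchy, has no bounded-occurrence form unless $\PSPACE=\PH$. This addresses the many-round version of a question of Drucker.

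The proof repeatedly conditions a prover on success, using approximate counting. We also prove, by a new switching lemma, that the number of alternations is optimal up to a constant factor relative to an oracle, for every constant value of $b/\lambda$.
\end{abstract}

\section{Introduction}

\subsection{Background: CSP games and soundness error}

A \emph{stochastic CSP} is a list $\psi$ of constraints of bounded arity on an ordered set of variables. Some variables belong to Arthur, who sets them to uniform random bits. The others belong to Merlin, who chooses their values from a finite alphabet. The variables are set in order and in public. We write $\Opt(\psi)$ for the expected fraction of satisfied constraints when Merlin plays optimally.

Approximating $\Opt(\psi)$ within a small constant captures a range of complexity classes. With no random variables it is $\NP$-hard, by the PCP Theorem~\cite{ALM}. Drucker~\cite{Dru} showed that with one Arthur move followed by one Merlin move it is complete for $\prAM$, the promise version of $\AM$. Arnon, Chiesa and Yogev~\cite{ACY} obtained hardness for $\AM[j]$ with $j=O(\log n)$ rounds. With unrestricted rounds it is $\PSPACE$-hard, by a theorem of Condon et al.~\cite{CFLS}.

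For use in reductions one wants each variable to occur in only a constant number of constraints. This can be arranged for $\NP$~\cite{PY}, and for the games between two opposed players that characterize the levels of the Polynomial Hierarchy $\PH$~\cite{HRT}. Drucker asked whether it can be arranged for his two-round game, and observed that the obstacle lies in the random variables. For many-round games, a positive answer is stated by Papadimitriou et al.~\cite[\S2 and \S3.1]{PPSW}, who attribute it to the proof in~\cite{CFLS}. We will see that this statement implies $\PSPACE=\PH$.

The question is tied to a basic one about interactive proofs. If every random variable has few occurrences, the payoff is sharply concentrated. The game is then an interactive proof whose soundness error is exponentially small \emph{in the total number of bits that the prover sends}. Repetition gives nothing like this: it reaches error $2^{-\lambda}$ at a cost of $\lambda\cdot\poly(n)$ bits. For Arthur's \emph{randomness} in two-round games, the cost can be reduced to $O(\lambda)+\poly(n)$~\cite{BGG}, and Drucker's theorem rests on this fact. Can the prover's \emph{communication} in a general interactive proof be reduced in the same way?

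Known simulations of provers who send $b$ bits~\cite{GH,GVW} take time exponential in $b$ when the number of rounds is unrestricted. The closest earlier result is due to Petrank and Tardos~\cite{PT}, building on~\cite{GOP}. They showed that a language with a proof of knowledge complexity $k$ and negligible error below $2^{-3k}$ lies in $\AM^{\NP}$. We know of no earlier bound below $\PSPACE$ for error $2^{-k/10}$, or even $2^{-b/10}$, when $k$, $b$ and the number of rounds are polynomial.

\subsection{Our results}

Our main theorem covers the entire range of errors. It uses a liberal measure of \emph{knowledge}, defined in Section~\ref{sec:ip}. A prover who sends $b$ bits has knowledge at most $b$, and statistical knowledge complexity $k$ in the sense of~\cite{GP} implies knowledge at most $k+2$. The verifier may use private coins and any polynomial number of rounds.

\begin{mythm}\label{thm:main}
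Suppose a promise problem $\Pi$ has an interactive proof with knowledge $k$ and soundness error $2^{-\lambda}$, where $\lambda\ge2$. Then:

(\ref{thm:main}.i) $\Pi$ is decidable in polynomial time with $O(1+k/\lambda)$ alternations;

(\ref{thm:main}.ii) if $\lambda\ge k/T+4$ for a constant integer $T\ge1$, then $\Pi\in\prAM^{\Sig{T}}$.
\end{mythm}

The case $T=1$ gives the class obtained by Petrank and Tardos. At the other extreme, the theorem says that with constant error, $k$ bits of knowledge can be replaced by $O(k)$ alternations. In between, it answers the question about amplification.

\begin{mycor}\label{cor:amp}
Suppose that some $\PSPACE$-complete or $\PP$-complete language has, for every polynomial $\lambda$, an interactive proof with error $2^{-\lambda}$ in which the prover sends $O(\lambda)+p(n)$ bits, where $p$ is a fixed polynomial. Then $\PH$ collapses. The same holds if only the knowledge is bounded in this way.
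\end{mycor}

In Section~\ref{sec:csp} we apply Theorem~\ref{thm:main} to stochastic CSPs.

\begin{mythm}\label{thm:csp}
Fix an arity $q$ and an alphabet $\Sigma$. Let $\psi$ be a stochastic $q$-CSP, with any number of rounds, in which each Arthur-variable occurs in at most $D\ge1$ constraints. Let $\eps\in(0,1)$. Then:

(\ref{thm:csp}.i) $\Opt(\psi)$ can be computed within $\pm\eps$ in time $\poly(|\psi|,1/\eps)$ with $O(D/\eps^2)$ alternations;

(\ref{thm:csp}.ii) a randomized Merlin running in time $\poly(|\psi|,1/\eps)$, with an oracle of the same complexity as in (\ref{thm:csp}.i), can achieve expected payoff at least $\Opt(\psi)-\eps$.
\end{mythm}

For constant $D$ and $\eps$ the problem is therefore not $\PSPACE$-hard unless $\PSPACE=\PH$. Together with~\cite{ALM,PY}, the theorem shows that bounded-occurrence stochastic CSPs have polynomial-time approximation schemes \emph{if and only if $\Polytime=\NP$}. Without the occurrence bound, the condition is $\Polytime=\PSPACE$.

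The theorem also locates the boundary between the two cases. Taking disjoint copies of the instances of~\cite{CFLS} gives $\PSPACE$-hardness with $D=|\psi|^\gamma$, for every $\gamma>0$. Hardness with $D=|\psi|^{o(1)}$ would put all of $\PSPACE$ in polynomial time with $n^{o(1)}$ alternations.

The application in~\cite{PPSW} was to online stochastic matching, and Braverman et al.~\cite{BDP} state that even its unweighted Bernoulli version is $\PSPACE$-hard to approximate within some constant factor. By the next claim, that statement would put $\PSPACE$ in polynomial time with $O(\log n)$ alternations. (The claim does not cover weighted matching, and it is consistent with $\NP$-hardness.)

\begin{myclm}\label{clm:match}
The optimal online value of an unweighted Bernoulli matching instance whose online vertices have degree at most $\Delta\ge2$ can be computed within a factor $1\pm\eps$ in polynomial time with $O(\eps^{-2}\log\Delta)$ alternations.
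\end{myclm}

Since constant-round interactive proofs collapse to $\AM$~\cite{BM,GS}, one might hope that a fixed level of the hierarchy suffices whenever $b=O(\lambda)$. The proof of Theorem~\ref{thm:main} relativizes, and we show in Section~\ref{sec:tight} that no relativizing argument improves its linear dependence on $b/\lambda$.

\begin{mythm}\label{thm:tight}
Relative to some oracle the following holds. For every $d\ge1$ there is a language outside $\Sig{d}$ that has a public-coin interactive proof with perfect completeness and soundness error $2^{-\lambda}$, in which the prover sends at most $5d\lambda$ bits. Here $\lambda=\Theta(n^2)$.
\end{mythm}

We do not settle Drucker's question for two rounds, where Theorem~\ref{thm:csp} is weaker than membership in $\prAM$. A positive answer would give every problem in $\prAM$ a protocol with $b=O(\lambda)$. We note that this consequence has no relativizing proof.

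\begin{myclm}\label{clm:am}
Relative to some oracle, there is a language in $\AM$ with no interactive proof of completeness $1/2$ and soundness error $2^{-\lambda}$, $\lambda\ge2$, in which the prover sends $O(\lambda)$ bits.
\end{myclm}

\subsection{Our methods}

The usual way to compute an optimal prover works backward through the rounds, and spends an alternation on each. We improve the prover in all rounds at once. Given a strategy, consider the transcript it generates \emph{conditioned on acceptance}, and let the next strategy imitate the prover's moves in that distribution. One such step needs only approximate counting, and so a constant number of alternations. If the current strategy succeeds with probability $\omega$, the step reduces the relative entropy from the honest interaction by about $\log(1/\omega)$. That relative entropy starts at about $k$ and is never negative. Hence one of the first $T$ strategies succeeds with probability about $2^{-k/T}$. This may be exponentially small, but it only has to exceed the soundness error.

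The iteration itself is well known. It belongs to the family of the Arimoto--Blahut algorithm~\cite{Ari,Bla}, and our telescoping estimate follows Arimoto's. In reinforcement learning it is called reward-weighted regression or success conditioning~\cite{DH,SFA,BS}. Berman, Haitner and Tentes~\cite{BHT} used it, as the recursive biased-continuation attack, against coin-flipping protocols. Our first strategy is Fortnow's simulation-based prover~\cite{For}, as in~\cite{GOP,PT}. What we add is the link between the convergence rate and alternation, together with an implementation in which counting errors do not compound.

For bounded-occurrence games, an exponentially small chance of a high payoff can be turned into a high expected payoff. Merlin plays as though Arthur's coins came from the conditioned distribution, and Marton's coupling~\cite{Mar} shows that few coins have to be imagined differently.

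Theorem~\ref{thm:tight} refines the oracle separation of interactive proofs from $\PH$ due to Aiello, Goldwasser and H\aa stad~\cite{AGH}. We hide a winning strategy among decoy leaves of a game tree. Merlin could reach the decoys if he knew Arthur's next move, but otherwise he almost never does. To a narrow DNF, however, decoys look at least as good as a winning strategy. This yields a random projection, in the sense of~\cite{RST}, that removes one level of a circuit at a cost of $O(\lambda)$ prover bits.

\section{Preliminaries}

\subsection{Basic definitions}

Logarithms are to base 2, and $\KL(\mu\|\nu)=\bE_{\tau\sim\mu}\log(\mu(\tau)/\nu(\tau))$. An alternating machine uses \emph{$T$ alternations} if each computation path has at most $T$ blocks of existential or universal steps. It \emph{computes} a function of polynomial output length if it decides the graph of that function. We write $\Sig{d}$ for the $d$-th existential level of $\PH$, and $\Val_\psi(\tau)$ for the fraction of constraints of $\psi$ satisfied by the assignment $\tau$.

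\subsection{Approximate counting and alternation}

\begin{mythm}\label{thm:count}\cite{Sto,JVV}
Given a circuit with gates for an oracle $O$, and $\xi>0$, the number of its satisfying assignments can be estimated within a factor $1\pm\xi$, deterministically with a $\Sig{2}^O$ oracle, in time polynomial in the circuit size and $1/\xi$. A randomized algorithm with an $\NP^O$ oracle does the same with failure probability $2^{-m}$, in time also polynomial in $m$. The machines involved do not depend on $O$.
\end{mythm}

We will nest this algorithm a nonconstant number of times. With alternation, the running times add.

\begin{mylem}\label{lem:nest}
Let $f_0,f_1,\dots$ be functions of $(x,u)$, where $|u|$ and the output length are bounded by a fixed polynomial in $|x|$. Suppose $f_0$ is polynomial-time computable, and a single machine computes $f_t(x,u)$ in time $\poly(|x|,t)$ with an oracle in $\Sig{2}^{f_{t-1}(x,\cdot)}$, itself given by a single machine. Then $f_t$ is computable in time $\poly(|x|,t)$ with $O(t)$ alternations.
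\end{mylem}

\begin{proof}
The assertion $f_t(x,u)=z$ has the form $\exists\forall\exists\,R$, where $R$ runs in polynomial time with oracle $f_{t-1}(x,\cdot)$. After these three blocks, guess the answers to all queries of $R$ and check that it accepts. Then universally choose one guessed answer and verify it recursively. Each level adds at most four blocks and a fixed polynomial amount of time.
\end{proof}

\subsection{Interactive proofs and knowledge}\label{sec:ip}

Fix an input $x$. The lengths of all messages are determined by $x$. We let the verifier $V$ finish by publishing any coins it has kept private, which does not affect soundness. A transcript is then a string $\tau\in\bits^N$ that determines whether $V$ accepts. Let $M\subseteq[N]$ be the positions written by the prover, and $A$ the remaining positions.

A \emph{prover strategy} $\pi$ gives a distribution $\pi(\cdot\mid\tau_{<i})$ on the next bit for each $i\in M$ and each prefix. We put $\pi(\tau)=\prod_{i\in M}\pi(\tau_i\mid\tau_{<i})$. Verifier strategies are defined in the same way, using $A$. Even with private coins, the law of $V$'s next bit given a prefix does not depend on the prover. So $V$ defines a verifier strategy $v$, and the transcript generated with $\pi$ has distribution $\pi v$.

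Every distribution $\mu$ on $\bits^N$ factors as $\mu=\mu^M\mu^A$, where the two strategies consist of its conditional probabilities. (On prefixes of probability zero we use a uniform bit.) For any prover strategy $\pi$ and verifier strategy $a$,
\begin{equation}\label{eq:chain}
\KL(\mu\|\pi a)=\KL_M(\mu,\pi)+\KL_A(\mu,a),
\end{equation}
where $\KL_M(\mu,\pi)=\bE_\mu\log(\mu^M/\pi)$ and $\KL_A(\mu,a)=\bE_\mu\log(\mu^A/a)$. Both terms are nonnegative, being sums of averages of one-bit relative entropies.

The \emph{soundness error} is at most $2^{-\lambda}$ if, on `no' instances, every prover is accepted with probability at most $2^{-\lambda}$. The proof system has \emph{knowledge $k$} if there is a probabilistic polynomial-time simulator, with output distribution $S=S_x$, such that on each `yes' instance some prover strategy $P$ satisfies
\begin{equation}\label{eq:know}
\Pr_{\tau\sim Pv}\left[\,\tau\text{ is accepting and }S(\tau)\ge2^{-k}(Pv)(\tau)\,\right]\ge1/2 .
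\end{equation}
This condition includes completeness. The integers $k$ and $\lambda$ are polynomially bounded and polynomial-time computable from $x$.

If the prover sends $b$ bits and completeness is at least $1/2$, the simulator that answers at random gives knowledge $b$. Suppose instead that completeness is at least $2/3$, and that the statistical knowledge complexity is $k$ in the fraction or oracle sense~\cite{GP}, even just for the honest verifier. After guessing any oracle answers, the simulator satisfies $S\ge2^{-k-1}S'$ for a distribution $S'$ at negligible statistical distance $\zeta$ from $Pv$. The event $S'(\tau)<(Pv)(\tau)/2$ has probability at most $2\zeta$ under $Pv$. So~\eqref{eq:know} holds with $k+2$ on all long enough inputs.

\section{A Prover with Few Alternations}

All of our upper bounds come from the following lemma.

\begin{mylem}\label{lem:prover}
Fix a verifier $V$ and a simulator $S$. For each input $x$ there are prover strategies $\pi_1,\pi_2,\dots$ with the following properties. Let $\omega_t$ be the acceptance probability of $\pi_t$. If $\omega_t>0$, let $\nu_t$ be $\pi_tv$ conditioned on acceptance.
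\begin{itemize}
\item[(\ref{lem:prover}.i)] In time $\poly(|x|,t,1/\eta)$ with $O(t)$ alternations, one can compute $\pi_t$ exactly, $\omega_t$ within a factor $1\pm\eta$, and the next-bit probabilities of $\nu_t$ within $\pm\eta$.
\item[(\ref{lem:prover}.ii)] If~\eqref{eq:know} holds on $x$, then for every $T\ge1$,
$$\max_{t\le T}\ \omega_t\ \ge\ 2^{-(k+1)/T-5/4}.$$
\end{itemize}
\end{mylem}

\begin{proof}
Put $\nu_0=S$, and let $\xi=2^{-s}$ be the largest power of two that is at most $1/(32N)$. We define $\pi_t$ from $\nu_{t-1}$. Given a prefix $u$ at which the prover moves, let $p=\nu_{t-1}(1\mid u)$, or $p=1/2$ if this is undefined. Let $\tilde p\in[0,1]$ be the estimate of $p$, within $\pm\xi$, produced by the deterministic procedure below. Let $\pi_t(1\mid u)$ be $(1-4\xi)\tilde p+2\xi$, rounded down to a multiple of $\xi$. Both bits get positive probability, and
$$\pi_t(1\mid u)\ge(1-4\xi)p,\qquad \pi_t(0\mid u)\ge(1-4\xi)(1-p).$$
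Since $(1-4\xi)^N\ge7/8>2^{-1/4}$, whenever $\nu_{t-1}$ is defined we have
\begin{equation}\label{eq:approx}
\pi_t(\tau)\ge2^{-1/4}\,\nu_{t-1}^M(\tau)\quad\text{for all }\tau.
\end{equation}

A move of $\pi_t$ can be sampled exactly from $s$ random bits and one query to $\pi_t$. Consider the oracle circuit that takes these bits and $V$'s coins, runs the interaction, and tests whether the transcript is accepting and begins with a given prefix $u$. The fraction of inputs satisfying it is $\omega_t\nu_t(u)$, where $\nu_t(u)$ is the probability of the prefix. For $t=0$ we use the circuit that runs $S$ and tests the prefix. Applying Theorem~\ref{thm:count} to $u0$ and $u1$ gives the estimates of next-bit probabilities, and detects when both counts are zero. Applying it to the empty prefix gives the estimate of $\omega_t$.

Thus $\pi_{t+1}$ is computable in a fixed polynomial time with a $\Sig{2}^{\pi_t}$ oracle, and Lemma~\ref{lem:nest} gives (\ref{lem:prover}.i). Note that $\nu_t$ is defined from the \emph{rounded} strategy $\pi_t$. This is why one precision $\xi$ suffices at all levels.

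\medskip
For (\ref{lem:prover}.ii), let $\mu$ be $Pv$ conditioned on the event in~\eqref{eq:know}. It is supported on accepting transcripts, and $\mu\le2Pv\le2^{k+1}S$ on its support. Hence, using~\eqref{eq:chain},
$$\KL(\mu\|\nu_0)\le k+1,\qquad \KL_A(\mu,v)\le\KL(\mu\|Pv)\le1 .$$
Every $\omega_t$ is positive, because $\pi_t$ gives every move positive probability. On the support of $\mu$ we have $\nu_t=\pi_tv/\omega_t$. By~\eqref{eq:chain} and~\eqref{eq:approx},
\begin{align*}
\KL(\mu\|\nu_t)&=\KL_M(\mu,\pi_t)+\KL_A(\mu,v)+\log\omega_t\\
&\le\KL_M(\mu,\nu_{t-1}^M)+5/4+\log\omega_t\\
&\le\KL(\mu\|\nu_{t-1})+5/4+\log\omega_t .
\end{align*}
Sum over $t\le T$. Since $\KL(\mu\|\nu_T)\ge0$, we get $\sum_{t\le T}\log(1/\omega_t)\le k+1+5T/4$, and (\ref{lem:prover}.ii) follows.
\end{proof}

\section{Small Error Implies Few Alternations}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (\ref{thm:main}.i), let $T=\lceil4(k+1)/\lambda\rceil$. Estimate $\omega_1,\dots,\omega_T$ within a factor $1\pm0.01$, and accept if some estimate exceeds $1.1\cdot2^{-\lambda}$. The estimates can be guessed together and checked in parallel, so this takes $O(T)=O(1+k/\lambda)$ alternations.

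If the algorithm accepts, then some $\omega_t$ exceeds $2^{-\lambda}$. This cannot happen on a `no' instance, since $\pi_t$ is a prover strategy. On a `yes' instance, Lemma~\ref{lem:prover} gives a $t$ with
$$\omega_t\ge2^{-\lambda/4-5/4}\ge2^{1/4}\cdot2^{-\lambda},$$
because $\lambda\ge2$. So the algorithm accepts.

For (\ref{thm:main}.ii), build $\pi_1,\dots,\pi_T$ with the randomized algorithm of Theorem~\ref{thm:count}. Arthur first publishes an independent random string for each level, to be used in all estimates at that level. Make each estimate fail with probability at most $2^{-N-10}/T$. With probability at least $0.99$ all estimates, for all prefixes, are correct, and then (\ref{lem:prover}.ii) holds as before. Whatever the strings are, each $\pi_t$ is a prover strategy, and by induction it is computable from them in polynomial time with a $\Sig{t}$ oracle.

On a `yes' instance with correct estimates, some $\omega_t$ is at least $2^{-k/T-9/4}\ge2\cdot2^{-\lambda}$. On a `no' instance all are at most $2^{-\lambda}$. Merlin names $t$ and proves the lower bound on $\omega_t$ by the Goldwasser--Sipser protocol~\cite{GS}, in which Arthur tests membership using a $\Sig{T}$ oracle. The reduction of constantly many rounds to two~\cite{BM} relativizes, so $\Pi\in\prAM^{\Sig{T}}$.
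\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:amp}]
Take $\lambda=p(n)+2$. Then $k=O(\lambda)$, so the language lies in $\Sig{d}$ for some $d$. In either case $\PP\subseteq\Sig{d}$, and Toda's theorem~\cite{Tod} gives $\PH\subseteq\Polytime^{\PP}\subseteq\Sig{d+1}$.
\end{proof}

\section{Stochastic CSPs with Bounded Occurrence}\label{sec:csp}

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
Let $\delta=1/\lceil4/\eps\rceil$, let $m$ be the number of constraints, and put $\lambda=\lfloor\delta^2m/(qD)\rfloor$. We may assume $\lambda\ge2$, by replacing $\psi$ with polynomially many disjoint copies played one after another. This changes neither $D$ nor $\Opt(\psi)$. Indeed, a strategy for the copies gives a strategy for $\psi$ with the same expected payoff: treat a random copy as the real game and simulate the rest.

Delete unused variables, and encode each Merlin-variable by $\lceil\log|\Sigma|\rceil$ bits through a fixed surjection onto $\Sigma$. Merlin then sends $b\le qm\lceil\log|\Sigma|\rceil$ bits, so $b/\lambda=O(D/\eps^2)$. For $i\in A$, let $c_i$ be the fraction of constraints containing variable $i$. Since $c_i\le D/m$ and $\sum c_i\le q$,
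$$\sigma^2:=\sum_{i\in A}c_i^2\le qD/m\le\delta^2/\lambda .$$

Let $W(u)$ be the optimal expected payoff from the prefix $u$. A move by Merlin never increases $W$, and an optimal move preserves it. If Arthur writes the next bit, at position $i$, then $W(u)$ is the average of $W(u0)$ and $W(u1)$. These differ by at most $c_i$, because Merlin can use the same continuation after either. By the Azuma--Hoeffding inequality, every strategy satisfies
$$\Pr[\Val_\psi(\tau)\ge\Opt(\psi)+\delta]\le e^{-2\delta^2/\sigma^2}\le2^{-\lambda}.$$
An optimal strategy satisfies the same bound for the event $\Val_\psi(\tau)\le\Opt(\psi)-\delta$.

Let $V_\alpha$ play the game and accept if $\Val_\psi(\tau)\ge\alpha$. It has completeness at least $3/4$ when $\Opt(\psi)\ge\alpha+\delta$, and soundness error $2^{-\lambda}$ when $\Opt(\psi)\le\alpha-\delta$. Run the algorithm of (\ref{thm:main}.i) in parallel for all multiples $\alpha$ of $\delta$ in $[0,1]$. It accepts $\alpha=0$. If $\alpha^*$ is the largest value it accepts, then
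$$\alpha^*-\delta<\Opt(\psi)<\alpha^*+2\delta .$$
This proves (\ref{thm:csp}.i).

\medskip
For (\ref{thm:csp}.ii), note that in accepting $\alpha^*$ the algorithm finds a $t=O(D/\eps^2)$ with $\omega_t>2^{-\lambda}$ for $V_{\alpha^*}$. The distribution $\nu=\nu_t$ is supported on assignments of value at least $\alpha^*$. By~\eqref{eq:chain},
$$\KL_A(\nu,v)\le\KL(\nu\|\pi_tv)=\log(1/\omega_t)<\lambda .$$
Merlin keeps an imaginary transcript $\tau'$ beside the real one $\tau$. At his own positions he samples $\tau'_i$ from $\nu(\cdot\mid\tau'_{<i})$ and plays it. At Arthur's positions he sees a fresh uniform bit $\tau_i$, and samples $\tau'_i$ from $\nu(\cdot\mid\tau'_{<i})$, optimally coupled with $\tau_i$. Then $\tau'$ has distribution $\nu$, and agrees with $\tau$ on $M$.

Let $e_i=\Pr[\tau_i\ne\tau'_i]$. The Pinsker and Jensen inequalities give $\sum_{i\in A}e_i^2\le\KL_A(\nu,v)<\lambda$. By Cauchy--Schwarz,
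$$\bE\Val_\psi(\tau)\ge\alpha^*-\sum_{i\in A}c_ie_i\ge\alpha^*-\sigma\sqrt\lambda\ge\alpha^*-\delta .$$
By (\ref{lem:prover}.i), each step can be implemented within statistical distance $\delta/N$, which costs at most a further $\delta$. The expected payoff is thus at least $\Opt(\psi)-4\delta\ge\Opt(\psi)-\eps$.
\end{proof}

We turn to matching. An \emph{unweighted Bernoulli instance} is a known bipartite graph whose online vertices $t=1,\dots,n$ arrive in order, independently, with probabilities $p_t$ given in binary. An arriving vertex may be matched, at once and irrevocably, to a free neighbor. Let $\Opt$ be the largest expected size of the matching. Here the number of decisions can far exceed $\Opt$, so we use knowledge in place of communication.

\begin{proof}[Proof of Claim~\ref{clm:match}]
Let $\delta=\eps/10$, and delete isolated vertices. If $\sum p_t\le\delta$, then $\Opt$ lies between $(1-\delta)\sum p_t$ and $\sum p_t$. Otherwise $\Opt\ge\delta/2$, and by taking disjoint copies we may assume $\Opt\ge20/\delta^2$.

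Let $W_t(U)$ be the optimal expected number of matches from time $t$ on, when $U$ is the set of free vertices. Removing a vertex from $U$ lowers $W_t$ by an amount in $[0,1]$. So some optimal deterministic policy matches whenever it can, and $W_t(U)=W_{t+1}(U)+p_tg_t(U)$, where $g_t(U)\in[0,1]$ is the gain from an arrival. Along any play $U$ only shrinks, so $W$ drops by at least $p_tg_t$ at step $t$. Hence $\sum p_tg_t\le\Opt$.

If $X_t$ indicates the arrival of $t$, the final matching has size at most $\Opt+\sum(X_t-p_t)g_t$, with equality under optimal play. The sum is a martingale with increments in $[-1,1]$ and total conditional variance at most $\Opt$. By Freedman's inequality~\cite{Fre}, it reaches $a>0$ with probability at most $\exp(-a^2/(2\Opt+2a/3))$.

For an integer $\theta\ge4/\delta^2$, let the verifier simulate the arrivals and accept if the prover makes $\theta$ matches. If $\Opt\le(1-\delta)\theta$, the soundness error is at most $2^{-\lambda}$ with $\lambda=\lfloor\delta^2\theta/2\rfloor\ge2$. If $\Opt\ge(1+\delta)\theta$, the optimal policy succeeds with probability at least $1/2$, by Chebyshev's inequality.

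Let the honest prover stop matching after $\theta$ matches. Let the simulator match each arrival to a uniformly random free neighbor, if there is one, until it has made $\theta$ matches. It gives each honest transcript at least $\Delta^{-\theta}$ times its true probability. So the knowledge is at most $\theta\lceil\log\Delta\rceil$, and Theorem~\ref{thm:main} separates the two cases with $O(\delta^{-2}\log\Delta)$ alternations. Try all $\theta$ up to the number of online vertices in parallel. The largest one accepted is within a factor $1\pm\eps$ of $\Opt$.
\end{proof}

\section{Evidence Against a Stronger Collapse}\label{sec:tight}

We now prove Theorem~\ref{thm:tight}. Throughout, $n$ is large. A quantity is \emph{tiny} if it is at most $2^{\poly(n)}e^{-2^n/3}$.

Let $\Gamma=\bits^{2n}$. Consider the tree of an $n$-round game in which, in each round, Merlin sends a letter $a\in\Gamma$ and Arthur replies with a uniform $r\in\Gamma$. An edge is a triple $(h,a,r)$, where $h$ is a node. The set of leaves is $\Lambda=(\Gamma^2)^n$. We use two kinds of random subsets of $\Lambda$.
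\begin{itemize}
\item A \emph{planted set} is obtained by choosing a uniform letter $a(h)$ at each node, independently, and taking all leaves consistent with this Merlin strategy.
\item A \emph{decoy} is obtained by calling each edge \emph{lucky} independently with probability $2^{-n}$, and taking all leaves whose path has at least $n/2$ lucky edges.
\end{itemize}

Let $I$ be a set of at most $2^{\poly(n)}$ \emph{blocks}, each with its own copy of the tree. For each $i\in I$, independently, let $G_i$ be a planted set, $K_i$ a decoy, and $B_i$ a union of $2^n$ further independent decoys. Write $G=\bigcup_i\{i\}\times G_i$, and define $K$ and $B$ likewise.

\begin{mylem}\label{lem:decoy}
Let $\cF$ be a family of subsets of $I\times\Lambda$, each of size at most $2^{n/2}$. The probability that $G$ contains a member of $\cF$ exceeds the probability that $K$ does by at most a tiny amount.
\end{mylem}

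\begin{proof}
Discard the members that $G$ cannot contain. For a remaining member $Y$, call the internal nodes on the paths to its leaves the \emph{nodes of $Y$}. At such a node $h$, all these paths use the same Merlin letter $a_Y(h)$. Among the edges leaving $h$, designate as \emph{heavy} one that leads to the most leaves of $Y$.

We have $Y\subseteq G$ exactly when $a(h)=a_Y(h)$ at every node of $Y$. A non-heavy edge at least halves the number of leaves of $Y$ below, so each path has at most $n/2$ such edges. Hence $Y\subseteq K$ if the heavy edge is lucky at every node of $Y$.

Start from the event ``some member passes the test at each of its nodes'', where the test at $h$ is $a(h)=a_Y(h)$. One node at a time, change the test to ``the heavy edge of $Y$ at $h$ is lucky''. When changing it at $h$, condition on the random choices at all other nodes. If a member avoiding $h$ passes, the event holds both before and after. Otherwise, let $j$ be the number of distinct letters $a_Y(h)$ among the members that pass everywhere else. Before the change the event has probability $j/|\Gamma|$. After it, by concavity in $j$, the probability is at least
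$$1-(1-2^{-n})^j\ \ge\ \frac{j}{|\Gamma|}\left(1-(1-2^{-n})^{|\Gamma|}\right)\ \ge\ \frac j{|\Gamma|}-e^{-2^n}.$$
There are $2^{\poly(n)}$ nodes, so the total loss is tiny.
\end{proof}

Choose independent \emph{mask} bits $u_{i,\ell,s}$, for $(i,\ell,s)\in I\times\Lambda\times\Gamma$, each equal to 1 with probability $2^{-n}$. The \emph{random projection} $\rho:\bits^I\to\bits^{I\times\Lambda\times\Gamma}$ is
$$\rho(y)_{i,\ell,s}=u_{i,\ell,s}\wedge\big[\,\ell\in B_i,\text{ or }y_i=1\text{ and }\ell\in G_i\,\big].$$
It is monotone, and its outputs in block $i$ depend only on $y_i$. For a Boolean function $f$ with $f(y)=0$, a \emph{certificate at $y$} is a set of coordinates such that $f$ vanishes on all inputs that agree with $y$ there. Our switching lemma is as follows.

\begin{mylem}\label{lem:switch}
For all polynomials $w,t$, and any polynomial bound on $\log|I|$, there is a polynomial $w'$ such that the following holds for large $n$. Let $F$ be a DNF of width $w$ on the variables $I\times\Lambda\times\Gamma$, and let $y\in\bits^I$. With probability at least $1-2^{-t}$ over $\rho$, either $F(\rho(y))=1$, or $F\circ\rho$ has a certificate at $y$ of size at most $w'$.
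\end{mylem}

\begin{proof}
Order the terms of $F$, and assume that none contains both a variable and its negation. For a set $Q$ of variables, obtain $F_Q$ by deleting every term that contains a negated variable of $Q$, and then erasing all negated literals from the remaining terms. So $F_Q$ is monotone, and $F\le F_Q$ on inputs that equal 1 on $Q$. Put $x=\rho(y)$.

\medskip
\emph{Step 1: removing negations.} We claim that, except with probability $2^{-t-1}$, if $F(x)=0$ then there is a set $Q$ of at most $wt$ variables with $x=1$ on $Q$ and $F_Q(x)=0$. We use an encoding argument in the style of Razborov~\cite{Raz}. Fix $G$ and $B$. The bits of $x$ are now independent, and each is either always 0 or equals 1 with probability $2^{-n}$.

Suppose $F(x)=0$, and let $Q_0=\emptyset$. At step $j$, let $T_j$ be the first term whose positive literals are satisfied by $x$ and which has no negated variable in $Q_{j-1}$. If there is none, stop with $Q=Q_{j-1}$. Otherwise, let $z_j$ be the first negated variable of $T_j$ that equals 1 in $x$. Form $Q_j$ by adding to $Q_{j-1}$ all variables of $T_j$ that equal 1 in $x$. Note that $z_j$ occurs in none of $T_1,\dots,T_{j-1}$.

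If $t+1$ steps are completed, let $x'$ be $x$ with $z_1,\dots,z_{t+1}$ set to 0. We can recover $x$ from $x'$ and the position of each $z_j$ in $T_j$. Indeed, suppose that $T_1,\dots,T_{j-1}$ are known and $z_1,\dots,z_{j-1}$ have been restored. The current string agrees with $x$ on these terms, so it determines $Q_{j-1}$. It satisfies the positive literals of $T_j$, and it is at most $x$ in every coordinate. So $T_j$ is still the first term meeting the two conditions, and we can find and restore $z_j$.

Since $\Pr[x]=(2^n-1)^{-(t+1)}\Pr[x']$, the probability of completing $t+1$ steps is at most $(w/(2^n-1))^{t+1}\le2^{-t-1}$.

\medskip
\emph{Step 2: the monotone case.} Let $H$ be a fixed monotone DNF of width $w$, and let $R$ be a polynomial. We claim that, except with probability $2^{-R/w}$ plus a tiny amount, if $H(x)=0$ then $H\circ\rho$ has a certificate at $y$ of size at most $Rw$.

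Fix the mask and all choices in the blocks with $y_i=1$. From now on $B$, $G$ and $K$ refer only to the other blocks. There is a family $\cF$ of sets of size at most $w$ such that, for $y'\ge y$, we have $H(\rho(y'))=1$ exactly when some member lies in $B\cup\bigcup_{i:y'_i=1}\{i\}\times G_i$. Say that a member $Y$ \emph{needs} the blocks that meet $Y\setminus B$.

Suppose $H(x)=0$, so that no member lies in $B$. Among the members lying in $B\cup G$, take a maximal collection with pairwise disjoint sets of needed blocks. If it has fewer than $R$ members, the blocks they need form a set $C$ of size at most $Rw$. Every member lying in $B\cup G$ needs a block of $C$, so by monotonicity $C$ is a certificate. It remains to bound the probability of the event
\begin{quote}
$\cE(B,G)$: no member lies in $B$, and some $R$ members lying in $B\cup G$ need pairwise disjoint sets of blocks.
\end{quote}
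For fixed $B$, this event says that $G$ contains one of a family of sets of size at most $Rw\le2^{n/2}$. By Lemma~\ref{lem:decoy}, we may replace $G$ with $K$ at a tiny cost.

Generate $(B,K)$ by drawing $2^n+1$ decoys in each block $i$ and choosing a uniform index $m_i$. Decoy $m_i$ becomes $K_i$, and the others form $B_i$. Fix the decoys, leaving the indices random. A \emph{cover} is a set of at most $w$ pairs $(i,j)$ whose decoys together contain a member of $\cF$. Block $i$ \emph{spoils} a cover if $(i,m_i)$ belongs to it.

Under $\cE(B,K)$ every cover is spoiled. Moreover, there are $R$ covers with pairwise disjoint sets of spoiling blocks. To get them, cover each of the $R$ members element by element, using decoy $m_i$ only for elements outside $B$.

Now reveal the indices as follows. While some cover is not spoiled by a revealed block, take the first such cover and reveal the indices of its blocks. Halt if it is still unspoiled. Given the past, a step spoils its cover with probability at most $w/(2^n+1)\le1/2$. Under $\cE(B,K)$ every step does so, and the process cannot end before $R$ blocks are revealed. This takes at least $R/w$ steps. Hence $\Pr[\cE(B,K)]\le2^{-R/w}$.

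\medskip
\emph{Step 3: combining the two.} There are at most $2^{p}$ sets $Q$ of size at most $wt$, for some polynomial $p$. Apply Step 2 to every $F_Q$, with $R=w(p+t+2)$. Including Step 1, the total failure probability is at most $2^{-t}$.

If nothing fails and $F(x)=0$, take $Q$ from Step 1 and a certificate $C$ for $F_Q\circ\rho$. Suppose $y'$ agrees with $y$ on $C$ and on the blocks meeting $Q$. Then $\rho(y')=1$ on $Q$, so $F(\rho(y'))\le F_Q(\rho(y'))=0$. We may take $w'=Rw+wt$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Fix $d$. Let $I_0=\bits^n$ and $I_j=I_{j-1}\times\Lambda\times\Gamma$. On input $1^n$ the verifier uses an oracle segment $x\in\bits^{I_d}$. Merlin names $i_0\in I_0$. In stage $j=1,\dots,d$, the parties play the tree game to a leaf $\ell$, Merlin names $s\in\Gamma$, and they set $i_j=(i_{j-1},\ell,s)$. The verifier accepts if $x_{i_d}=1$.

Let $\lambda=\lfloor n^2/2\rfloor-3n$. Merlin sends $n+d(2n^2+2n)\le5d\lambda$ bits. Call $x$ a \emph{yes-segment} if the optimal acceptance probability is 1, and a \emph{no-segment} if it is at most $2^{-\lambda}$.

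Take independent random projections $\rho_j:\bits^{I_{j-1}}\to\bits^{I_j}$. Given $y^0\in\bits^{I_0}$, put $y^j=\rho_j(y^{j-1})$. By the Chernoff bound, except with tiny probability, every pair $(i,\ell)$ has a mask bit equal to 1, and in every decoy each pair $(h,a)$ has at most $2^{n+1}$ lucky edges. Suppose both conditions hold.

If $y^0\ne0$, Merlin maintains $y^j_{i_j}=1$ by following the planted strategies, so $y^d$ is a yes-segment. If $y^0=0$, acceptance requires a stage with $y^{j-1}_{i_{j-1}}=0$ and $y^j_{i_j}=1$. The leaf reached in that stage must lie in $B_{i_{j-1}}$. Take a union bound over the stage, the decoy, and the set of lucky rounds. The acceptance probability is at most
$$d\cdot2^n\cdot2^n\cdot(2^{1-n})^{n/2}\le2^{-\lambda},$$
so $y^d$ is a no-segment.

Define a \emph{$\Sigma_1$-circuit} to be a DNF of polynomial width. A \emph{$\Sigma_j$-circuit} is an OR of $2^{\poly(n)}$ negations of $\Sigma_{j-1}$-circuits, with negations pushed to the inputs. When the rest of the oracle is fixed, a $\Sig{d}$ machine on input $1^n$ computes a $\Sigma_d$-circuit $C_d$ of the segment~\cite{FSS}. Suppose $C_d$ accepts all yes-segments and rejects all no-segments.

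For $j=d,\dots,2$ we build a $\Sigma_{j-1}$-circuit $C_{j-1}$ from $C_j$ and $\rho_j$. Apply Lemma~\ref{lem:switch} with $t$ exceeding the logarithm of the size of $C_j$ by at least $n$. Replace each bottom DNF $F$ with the AND of all clauses of width at most $w'$ that are implied by $F\circ\rho_j$. This CNF agrees with $F\circ\rho_j$ wherever the latter equals 1 or has a certificate of size at most $w'$. Bottom CNFs are treated dually. Merging two levels gives $C_{j-1}$, which does not depend on $y^0$.

The projection $\rho_j$ is independent of the pair $(C_j,y^{j-1})$. So for each $y^0$, we have $C_{j-1}(y^{j-1})=C_j(y^j)$ except with probability $2^{-n}$. It follows that, with probability $1-o(1)$ over the projections and a uniform unit vector $e\in\bits^{I_0}$, the DNF $C_1$ satisfies
$$C_1(\rho_1(0))=0\quad\text{and}\quad C_1(\rho_1(e))=1 .$$
Apply Lemma~\ref{lem:switch} once more. With probability $1-o(1)$, the function $C_1\circ\rho_1$ has a certificate at $0$ of polynomial size, which can be chosen independently of $e$. It contains the nonzero coordinate of $e$ with probability at most $\poly(n)/2^n$. This is a contradiction.

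So every $\Sig{d}$ machine errs on some yes- or no-segment at every large length. Enumerate the pairs consisting of $d$ and a $\Sig{d}$ machine, reserving a separate part of the oracle for each $d$. For each pair, choose a large $n$ beyond all queries of earlier stages, set the other undecided segments that the machine can reach to zero, and install a segment on which it errs. The zero segment is a no-segment. For each $d$, the set of $1^n$ whose segment is a yes-segment is the required language.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:am}]
A segment is now a set of pairs $(r,z)\in\bits^n\times\bits^{n^2}$, called \emph{witnesses}. It is a yes-segment if every $r$ has a witness, and a no-segment if at most a third do. Any oracle made of such segments defines a unary language in $\AM$. By diagonalization as above, it suffices to defeat, at a large length $n$, a given verifier and constant $c$. Let the prover send $b$ bits, and put $\lambda=\max(2,b/c)$. Assuming completeness $1/2$ on all yes-segments, we find a no-segment with acceptance probability above $2^{-\lambda}$.

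Choose one uniform witness for each $r$. For fixed verifier coins and fixed prover messages, each query finds a new witness with conditional probability at most $2^{1-n^2}$. So the verifier finds $j$ or more with probability at most $2^{-jn^2/2}$. Take $j=\lceil2(b+3)/n^2\rceil$, and take a union bound over the $2^b$ message sequences. With probability at least $1/2-1/8$, the honest interaction accepts after finding at most $2(b+3)/n^2$ witnesses.

Now keep each witness independently with probability $1/4$, leaving the prover unchanged. The verifier still accepts if all the witnesses it found survive. The result is a no-segment except with probability $\exp(-\Omega(2^n))$. So on some no-segment, some prover succeeds with probability at least
$$\tfrac13\cdot2^{-4(b+3)/n^2}\ge\tfrac13\cdot2^{-\lambda/10}>2^{-\lambda}.$$
\end{proof}

\section{Questions for Further Research}

\begin{itemize}
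\item Is the two-round bounded-occurrence problem $\prAM$-hard? Does $\AM$ at least have protocols with $b=O(\lambda)$ unconditionally? Claim~\ref{clm:am} shows that a proof would have to be nonrelativizing.

\item Does $\coNP$ have interactive proofs with $b=O(\lambda)$? By Theorem~\ref{thm:main}, such a protocol could not extend to exact counting, as the known protocols do, unless $\PH$ collapses.

\item Theorem~\ref{thm:tight} concerns oracle games. Can the locality of a CSP be used to bring Theorem~\ref{thm:csp} down to a level of the hierarchy that does not depend on $\eps$?

\item Is there an analogue of Theorem~\ref{thm:main} for quantum interactive proofs?
\end{itemize}

\end{document}
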